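\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ph}{\varphi}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\uq}{\mathbf{q}}
\newcommand{\sq}{\sideset{}{'}\sum}

\title[Sparse moduli beyond the square-root barrier]
{Primes in progressions to sparse moduli beyond the square-root barrier and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Bombieri--Vinogradov type theorem for sparse sets of moduli beyond the range of the generalized Riemann hypothesis. For small $\delta>0$ and $Q\le x^{1/2+\delta}$, all but $Qx^{-\delta}$ moduli $q\le Q$ satisfy $\pi(x;q,a)=(1+O(\delta))\pi(x)/\ph(q)$ for every $a$ coprime to $q$ with $0<|a|\le x^\delta$. The power saving in the exceptional set allows the moduli to be restricted to any set of density $Q^{-\delta}$. As an application, for every incomplete norm form of degree $n$ in $n-k$ variables with $n/k$ large enough, there are infinitely many primes $p$ such that $p-1$ has a prime divisor $\gg p^{1/2+\delta_0}$ represented up to sign by the form. Here $\delta_0>0$ is absolute.
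\end{abstract}

\maketitle

\section{Introduction}

The Bombieri--Vinogradov theorem shows that the primes up to $x$ are equidistributed to almost all moduli $q\le x^{1/2-\varepsilon}$. Its exceptional set may have density $(\log x)^{-A}$, so it says nothing about a polynomially thin sequence of moduli. This is a principal motivation for large sieve inequalities with sparse moduli. After work of Baier and Zhao \cite{BZ}, Baker reached the level of distribution $9/20$ for the values of a polynomial in one variable \cite{Ba1}, and the level $1/2$ for squares \cite{Ba3}. Halupczok and Munsch \cite{HM} treated polynomials in several variables, with a level slightly above $2/5$. They deduced that $p-1$ infinitely often has a prime divisor $\gg p^{2/5+o(1)}$ which is a value of an incomplete norm form, and explained that their conjectural large sieve inequality would give the level $1/2$.

The level $1/2$ is the limit of large sieve arguments. It is also what the generalized Riemann hypothesis gives for each modulus, and a proof of this hypothesis has recently been announced \cite{Al,Liu}. The remaining question is whether a sparse set of moduli can be taken past $x^{1/2}$. For dense sets this was achieved by Bombieri, Friedlander and Iwaniec \cite{BFI2,BFI3}. Larger moduli are reached in \cite{Mik}, \cite{MayI} and \cite[Cor.~37]{TP}. All these results allow an exceptional set whose density is at least a negative power of $\log x$. For a sparse set, Merikoski \cite{Mer} passed the barrier with a lower bound for squares of smooth numbers. He used the factorization of the moduli, which is not available for prime values of a polynomial.

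In this paper we obtain a Bombieri--Friedlander--Iwaniec type theorem with a power-saving exceptional set. It applies to every set of moduli that is sparse by at most a small power, whatever its structure. In Section~\ref{sec:conv} we prove two convolution estimates with power savings. They build on the dispersion arguments of Fouvry \cite{Fo} and of \cite{BFI2,BFI3}, with the small conductors removed as in Drappeau's work \cite{Dr1,Dr2}. In Section~\ref{sec:BV} we deduce our main result, Theorem~\ref{th:main}. The primes are decomposed so that every term not admitting a power saving is bounded for each modulus separately. In Section~\ref{sec:adm} we pass to polynomial moduli and obtain the exponent $1/2+\delta_0$ for incomplete norm forms with sufficiently many variables. As far as we know, no exponent above $1/2$ was available for any such sparse form, even under the generalized Riemann hypothesis.

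\section{Convolution estimates for large moduli}\label{sec:conv}

\subsection{Notation and conventions}
We fix a small $\delta>0$ and put $\eta=C_0\delta$. Here $C_0$ is a large absolute constant, and $\delta$ is so small that $\eta$ is small too. The number $x$ is large in terms of $\delta$. Implied constants are absolute, except that in Section~\ref{sec:adm} they may depend on the polynomial.

We write $U\lesssim V$ if $|U|\le x^{o(1)}V$. We write $U\pl V$ if $|U|\le x^{O(\delta)}V$, where the constant in the exponent does not depend on $C_0$. We choose $C_0$ so that each of the finitely many bounds $U\pl x^{-\eta/8}V$ met below implies $|U|\le x^{-6\delta}V$.

The notation $m\sim M$ means $M\le m<2M$. We put $\e(t)=\exp(2\pi it)$. A bar in a fraction denotes the inverse modulo the denominator, and $S(m,n;c)$ is the Kloosterman sum. Norms are $\ell^2$-norms. We fix a smooth function $\psi\ge0$ supported in $[1/2,16]$ and equal to $1$ on $[1,8]$.

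\subsection{Setting of the problem}
Throughout, unless stated otherwise,
\begin{equation}\label{eq:par}
\begin{gathered}
R=x^{6\delta},\qquad w=x^\eta,\qquad z=x^{1/6-\eta},\\
0<|a|\le x^\delta,\qquad x^{1/2-3\delta}\le Q\le x^{1/2+\delta}.
\end{gathered}
\end{equation}
An integer is \emph{rough} if it has no prime factor below $z$. A dashed sum runs over $q\sim Q$ with $(q,a)=1$. Let $\mathcal X_q$ be the set of characters modulo $q$ of conductor at most $R$, so that $\#\mathcal X_q\le R\tau(q)$. For a finitely supported sequence $f$ put $\tilde f(\chi)=\sum_n f(n)\chi(n)$ and
\begin{align*}
\Delta(f;q)&=\sum_{n\equiv a\,(q)}f(n)-\frac1{\ph(q)}\sum_{(n,q)=1}f(n),\\
\Delta_R(f;q)&=\sum_{n\equiv a\,(q)}f(n)-\frac1{\ph(q)}\sum_{\chi\in\mathcal X_q}\ov\chi(a)\tilde f(\chi).
\end{align*}
For a convolution $f=\alpha*u$ of length about $x$, we seek the bound
\begin{equation}\label{eq:goal}
\sq_q|\Delta_R(f;q)|\lesssim xR^{-1/2}=x^{1-3\delta}.
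\end{equation}
The large sieve bound for this sum contains the term $Qx^{1/2}$, so it is trivial for $Q\ge x^{1/2}$.

We write $\Delta_R(\alpha*u;q)=\sum_m\alpha_mF_q(m)$, where $F_q=A_q-B_q$ and
\[
A_q(m)=\sum_{mk\equiv a\,(q)}u(k),\qquad
B_q(m)=\frac1{\ph(q)}\sum_{\chi\in\mathcal X_q}\chi(m)\ov\chi(a)\tilde u(\chi).
\]
By orthogonality,
\begin{equation}\label{eq:F}
F_q(m)=\frac1{\ph(q)}\sum_{\chi\notin\mathcal X_q}\chi(m)\ov\chi(a)\tilde u(\chi).
\end{equation}

\subsection{Sums of Kloosterman sums}
We use two standard consequences of Weil's bound. If $(b,q)=1$ and $I$ is an interval of length at most $q$, then
\begin{equation}\label{eq:weil1}
\sum_{y\in I,\ (y,q)=1}\e(b\ov y/q)\ll q^{1/2+o(1)}.
\end{equation}
For arbitrary bounded intervals $I,J$ we have
\begin{equation}\label{eq:weil2}
\sum_{\substack{m\in I,\ n\in J\\ mn\equiv b\,(q)}}1
=\frac1{\ph(q)}\sum_{\substack{m\in I,\ n\in J\\ (mn,q)=1}}1+O(q^{1/2+o(1)}).
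\end{equation}
Indeed, complete periods contribute equally to the two sides, and shorter intervals are treated by completion.

The next lemma is \cite[Thm.~12]{DI}, with the correction in \cite{BFIc}.

\begin{lemma}\label{lem:DI12}
Let $C,D,Y,U,V\ge1$ be at most $x^{O(1)}$. Let $b_{n,u,v}$ be supported on $0<|n|\le Y$, $u\asymp U$, $v\asymp V$. Then
\[
\sum_{n,u,v}b_{n,u,v}\sum_{\substack{c,d\\(ud,vc)=1}}\psi\Big(\frac cC\Big)\psi\Big(\frac dD\Big)\e\Big(\frac{n\,\ov{ud}}{vc}\Big)\lesssim\mathcal K\|b\|,
\]
where
\[
\mathcal K^2=CV(UV+Y)(C+DU)+C^2DV\sqrt{(UV+Y)U}+D^2YU .
\]
\end{lemma}

We also need a special case of \cite[Thm.~9]{DI}, combined with the bound $7/64$ of Kim and Sarnak \cite{KS} towards Selberg's eigenvalue conjecture.

\begin{lemma}\label{lem:DI9}
Let $s$ be an integer and $1\le Y,J\le s\le C^2\le x^{O(1)}$. Let $g$ be a smooth function supported in a fixed compact subset of $(0,\infty)^3$, with bounded derivatives of each order. For any coefficients $\omega_n$ and $\omega'_j$,
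\[
\sum_{n,j}\omega_n\omega'_j\sum_{(c,s)=1}g\Big(\frac nY,\frac jJ,\frac cC\Big)S(n\ov s,\pm j;c)
\lesssim\frac{(C\sqrt s)^{39/32}}{(YJ)^{7/64}}\|\omega\|\,\|\omega'\|.
\]
\end{lemma}

\subsection{Convolutions with a short prime factor}
The range in our first estimate is the one that Fouvry \cite{Fo} obtained with a logarithmic saving.

\begin{theorem}\label{th:short}
Let $w\le L\le z$ and $x/R\le ML\le x$. Let $\alpha$ and $u$ be bounded by $1$, with $\alpha$ supported on $m\sim M$ and $u$ on primes $p\sim L$. Then \eqref{eq:goal} holds for $f=\alpha*u$.
\end{theorem}

\begin{proof}
By the Cauchy--Schwarz inequality in $m$, it suffices to show that
\begin{equation}\label{eq:disp1}
\sq_{q_1}\sq_{q_2}\Big|\sum_m\psi(m/M)F_{q_1}(m)\ov{F_{q_2}(m)}\Big|\lesssim\frac{ML^2}R .
\end{equation}
Put $q_0=(q_1,q_2)$ and $G=R^3$, so that $G<L$. We have $B_q(m)\lesssim RL/Q$. Since $mp\ne a$, the divisor bound gives $\sum_q|A_q(m)|\lesssim L$.

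\medskip
\noindent\textbf{Large common factors.}
Suppose that $q_0>G$. For each $q_1$ there are $\lesssim Q/G$ such $q_2$. Hence the terms containing a factor $B$ contribute $\lesssim ML^2R^2/G$.

For $A_{q_1}\ov{A_{q_2}}$ we count solutions of $q_i\mid mp_i-a$, $i=1,2$. Those with $p_1=p_2$ number $\lesssim ML$. Otherwise $q_0$ divides $p_1-p_2\neq0$ and $m$ lies in one class modulo $q_0$, which gives $\lesssim ML^2/G$ solutions. All these bounds are acceptable.

\medskip
\noindent\textbf{Mean values.}
From now on $q_0\le G$. For a periodic function $\Phi$ with mean $\langle\Phi\rangle$, write
\[
\sum_m\psi(m/M)\Phi(m)=M\wh\psi(0)\langle\Phi\rangle+\mathcal R(\Phi).
\]
By \eqref{eq:F}, only pairs of characters induced by the same primitive character contribute to $\langle F_{q_1}\ov{F_{q_2}}\rangle$. Its conductor $t$ divides $q_0$ and exceeds $R$. Passing to the primitive character changes $\tilde u(\chi)$ by $O(\log x)$, and $\sum_{\chi\bmod t}|\tilde u(\chi)|^2\ll L^2$ because $t\le L$. The mean values therefore contribute $\lesssim M\sum_{t>R}L^2/t^2\ll ML^2/R$.

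We have $\mathcal R(\Phi)\ll1$ if $\Phi$ is the indicator function of a residue class. Both $A_q$ and $B_q$ are linear combinations of such functions. The absolute values of the coefficients sum to $O(L)$ for $A_q$. For $B_q$ they sum to $\lesssim R^2L/Q$, by M\"obius inversion of $(m,q)=1$. So the remainders containing a factor $B$ total $\pl QL^2$. This is acceptable since $M\ge x^{5/6}/R$.

It remains to treat $\mathcal R(A_{q_1}\ov{A_{q_2}})$. For $p_1=p_2$, the sums and the mean values both total $\lesssim ML$.

\medskip
\noindent\textbf{Reduction to Kloosterman fractions.}
Let $p_1\ne p_2$, $q_1=q_0d$ and $q_2=q_0c$, so that $(c,d)=1$. The congruences $mp_i\equiv a\pmod{q_i}$ are soluble precisely when $g=(p_1-p_2)/q_0$ is an integer and $(p_2d,p_1c)=1$. They then define a class $m_0$ modulo $q_0cd$.

Write $m_0p_1=a+q_0ds$. Since
\[
q_0p_2ds=p_1(m_0p_2-a)+a(p_1-p_2),
\]
we have $p_2ds\equiv ag\pmod{p_1c}$. Thus
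\[
\frac{m_0}{q_0cd}\equiv\frac{ag\,\ov{p_2d}}{p_1c}+\frac a{p_1q_0cd}\pmod1 .
\]
By Poisson summation the remainder for this class is
\[
\sum_{h\ne0}\e\Big(\frac{hm_0}{q_0cd}\Big)\int\psi\Big(\frac{\xi q_0cd}M\Big)\e(-h\xi)\,d\xi .
\]
We may truncate at $|h|\le H=x^\delta Q^2/M$, and $H\pl L$. Dropping the term $a/(p_1q_0cd)$ costs $\pl MLH^2/Q^2$ in total, which is acceptable. The integral is supported on $0<\xi\pl M/Q^2$.

The indicator function of $p_1\ne p_2$ is four times the probability that $p_1\in\mathcal P$ and $p_2\notin\mathcal P$, for a uniformly random set $\mathcal P$ of primes $p\sim L$. So the remaining contribution to \eqref{eq:disp1} is
\[
\pl\frac M{Q^2}\sum_{c,d\sim Q/q_0}|\Sigma(c,d)|,\qquad
\Sigma(c,d)=\sum_{\substack{p_1,p_2,h\\(p_2d,p_1c)=1}}\omega(p_1,p_2,h)\,\e\Big(\frac{ahg\,\ov{p_2d}}{p_1c}\Big),
\]
for some $q_0\le G$, some $\mathcal P$, and some $|\omega|\le1$ supported on
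\[
p_1\in\mathcal P,\qquad p_2\notin\mathcal P,\qquad q_0\mid p_1-p_2,\qquad 0<|h|\le H.
\]
By the Cauchy--Schwarz inequality, it is enough to prove that
\begin{equation}\label{eq:B}
\sum_{c,d}\psi\Big(\frac{q_0c}Q\Big)\psi\Big(\frac{q_0d}Q\Big)|\Sigma(c,d)|^2\pl x^{-\eta}Q^2L^4 .
\end{equation}

\medskip
\noindent\textbf{Proof of \eqref{eq:B}.}
Open the square. By the choice of $\mathcal P$, the coprimality conditions become $(p_2p_2'd,p_1p_1'c)=1$. The phase is
\[
\e\Big(\frac{n\,\ov{p_2p_2'd}}{p_1p_1'c}\Big),\qquad n=a(hgp_1'p_2'-h'g'p_1p_2).
\]
Note that $0<|g|<L$. If $p_i\ne p_i'$ for some $i$, then the four primes and $n$ determine $h$ modulo $p_i$. This leaves $\pl1$ pairs $(h,h')$.

The equation $n=0$ reads
\[
h(1/p_2-1/p_1)=h'(1/p_2'-1/p_1').
\]
It has $O(L^2H)$ solutions with $(p_1,p_2)=(p_1',p_2')$. In any other solution $p_1$ or $p_2$ divides $h$, and $(p_1,p_2,h,h')$ determines $(p_1',p_2')$. So there are $\pl L^3$ solutions in all, and they contribute $\pl Q^2L^3$.

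For $n\ne0$ we collect the terms according to $(n,p_2p_2',p_1p_1')$. The resulting coefficients satisfy $\|b\|^2\pl L^4H^2+L^2H^3\pl L^6$. Apply Lemma~\ref{lem:DI12} with $C=D=Q/q_0$, $U=V=L^2$ and $Y\pl L^4$. Then $\mathcal K^2\pl Q^2L^8+Q^3L^5$, so the left side of \eqref{eq:B} is
\[
\pl Q^2L^4\Big(\frac1L+\frac{L^3}Q+\Big(\frac{L^3}Q\Big)^{1/2}\Big).
\]
Since $x^\eta\le L\le x^{1/6-\eta}$, this proves \eqref{eq:B}.
\end{proof}

\subsection{Triple convolutions}
Let $X=MNL$ satisfy $x/R\le X\le x$, and suppose that $L\ge z$. Write
\[
L=X^\lambda,\qquad K=NL=X^{1/2+\sigma}.
\]
We call $(\sigma,\lambda)$ \emph{admissible} if $\eta\le\sigma\le1/10$, $\lambda\le3/10$, and one of the following holds:
\begin{enumerate}
\item[(a)] $\lambda\ge3\sigma+\eta$, \ $\lambda+\sigma\le1/3-\eta$ \ and \ $\lambda+4\sigma\le1/2-\eta$;
\item[(b)] $\lambda\ge2\sigma+\eta$ \ and \ $103\lambda+39\sigma\le25-32\eta$.
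\end{enumerate}
Ranges of both kinds go back to \cite{BFI2,BFI3}, and a power saving in a range like (a) is due to Drappeau \cite{Dr1}. In case (b) we keep a congruence that is discarded in case (a), and pass it through Poisson summation. This is what covers products of five primes.

\begin{lemma}\label{lem:exp}
Let $(\sigma,\lambda)$ be admissible. Let $a',r,H$ be integers with $0<|a'|\le x^\delta$ and $1\le r,H\pl X^\sigma$, and let $|\gamma_l|,|\xi_h|\le1$. Put
\[
\mathcal E=\sum_{\substack{K\le c<8K,\ N\le d<4N\\(cd,r)=1}}\Big|\sum_l\sum_{0<|h|\le H}\gamma_l\xi_h\,\e\Big(\frac{a'h\ov v}c\Big)\Big|,
\]
where $l\sim L$ runs over the primes for which $v=(dl-c)/r$ is an integer coprime to $c$. Then $\mathcal E\pl x^{-\eta/4}K^2/r$.
\end{lemma}

\begin{proof}
In both cases $rH\pl x^{-\eta}L$. Write $d=bc+ry$ with $1\le b\le r$ and $(b,r)=1$. Then $v$ is an integer if and only if $bl\equiv1\pmod r$. In that case
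\begin{equation}\label{eq:v}
v\equiv yl\pmod c,\qquad rv\equiv dl\pmod c .
\end{equation}
For primes $l,l'\sim L$ let
\[
\omega_{l,l'}(n)=\sum_{a'(hl'-h'l)=n}\xi_h\ov{\xi_{h'}}.
\]
If $l\ne l'$, then $n$ determines $(h,h')$ and cannot vanish, because $2H<L$. Hence $\|\omega_{l,l'}\|\ll H$. If $l=l'$, then $\omega_{l,l}(0)\ll H$ and $\|\omega_{l,l}\|\ll H^{3/2}$. Since $rH\le L$, it follows that
\begin{equation}\label{eq:norms}
\sum_{l\equiv l'\,(r)}\|\omega_{l,l'}\|^i\ll\frac{L^2H^i}r\qquad(i=1,2).
\end{equation}

\medskip
\noindent\textbf{Case (a).}
Use the second congruence in \eqref{eq:v}, apply the Cauchy--Schwarz inequality, and drop the relation between $b$, $c$ and $d$. This gives
\[
\mathcal E^2\ll KN\sum_b\sum_{(c,d)=1}\psi\Big(\frac cK\Big)\psi\Big(\frac dN\Big)
\Big|\sum_{\substack{bl\equiv1\,(r)\\(l,c)=1}}\sum_h\gamma_l\xi_h\,\e\Big(\frac{a'hr\,\ov{dl}}c\Big)\Big|^2 .
\]
Opening the square produces the phases $\e(nr\,\ov{ll'd}/c)$ with $l\equiv l'\pmod r$. The terms $n=0$ contribute $\ll K^2N^2LH$.

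To the other terms we apply Lemma~\ref{lem:DI12} with $C=K$, $D=N$, $U=Y=L^2$ and $V=1$. The coefficients have norm $\ll LHr^{-1/2}$ by \eqref{eq:norms}, and $\mathcal K^2\ll K^2L^3+K^2NL^2$. Therefore
\begin{align*}
\frac{r^2\mathcal E^2}{K^4}&\lesssim\frac{r^2H}L+r^{3/2}H\Big(\frac{L^{1/2}}N+\frac1{N^{1/2}}\Big)\\
&\pl X^{3\sigma-\lambda}+X^{\frac32(\lambda+\sigma-\frac13)}+X^{\frac12(\lambda+4\sigma-\frac12)}\pl x^{-\eta/2}.
\end{align*}

\medskip
\noindent\textbf{Case (b).}
Now use the first congruence in \eqref{eq:v}, and keep $y$ as a variable:
\[
\mathcal E^2\ll KN\sum_b\sum_{(c,y)=1}\psi\Big(\frac cK\Big)\psi\Big(\frac{bc+ry}N\Big)
\Big|\sum_{\substack{bl\equiv1\,(r)\\(l,c)=1}}\sum_h\gamma_l\xi_h\,\e\Big(\frac{a'h\,\ov{yl}}c\Big)\Big|^2 .
\]
Open the square. As $r\le N$, the terms $n=0$ contribute $\ll K^2N^2LH/r$. For $n\ne0$, Poisson summation turns the sum over $y$ into
\[
\frac N{rc}\sum_{j\in\mathbb Z}\e\Big(\frac{jb}r\Big)\wh\psi\Big(\frac{jN}{rc}\Big)S(n\,\ov{ll'},j;c).
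\]
The factor $\e(jb/r)$ does not depend on $c$, so it can serve as a coefficient in Lemma~\ref{lem:DI9}.

For $j=0$ the Kloosterman sum is at most $(n,c)$ in absolute value. These terms contribute $\lesssim KN\cdot(L^2H^2/r)\cdot N/r$. The terms $|j|>x^\delta rL$ are negligible. Split the rest smoothly into dyadic ranges of $|n|$ and $|j|$, both below $L^2$. Lemma~\ref{lem:DI9} with $s=ll'$ and $C=K$ bounds the sum over $n,j,c$, for each pair $l,l'$, by
\[
\pl\frac N{rK}(KL)^{39/32}(rL)^{25/64}\|\omega_{l,l'}\|.
\]
Together with \eqref{eq:norms}, this yields
\begin{align*}
\frac{r^2\mathcal E^2}{K^4}&\pl\frac{rH}L+\frac{H^2}K+\frac{Hr^{25/64}L^{103/64}}{K^{25/32}}\\
&\pl X^{2\sigma-\lambda}+X^{\sigma-1/2}+X^{(103\lambda+39\sigma-25)/64}\pl x^{-\eta/2}.\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{th:triple}
Let $(\sigma,\lambda)$ be admissible, and let $\alpha,\beta,\gamma$ be bounded by $1$. Suppose that $\alpha$ is supported on $[M,4M)$, $\beta$ on the rough integers in $[N,4N)$, and $\gamma$ on primes $l\sim L$. Then \eqref{eq:goal} holds for $f=\alpha*\beta*\gamma$.
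\end{theorem}

\begin{proof}
The sequence $u=\beta*\gamma$ is $O(1)$ and supported on rough integers in $[K,8K)$. Put $V_0=MK^2/Q$. By the Cauchy--Schwarz inequality in $q$ and $m$, it suffices to show that
\[
\mathcal V=\sum_{(q,a)=1}\psi(q/Q)\sum_m\psi(m/M)|F_q(m)|^2\lesssim V_0/R .
\]
Poisson summation gives
\[
\mathcal V=\sum_{(q,a)=1}\psi\Big(\frac qQ\Big)\frac Mq\sum_h\wh\psi\Big(\frac{hM}q\Big)\sum_{m\bmod q}|F_q(m)|^2\e\Big(\frac{hm}q\Big).
\]
We may truncate at $|h|\le H=\lceil x^\delta Q/M\rceil$, and $H\pl X^\sigma$.

\medskip
\noindent\textbf{The zero frequency.}
By \eqref{eq:F}, the inner sum for $h=0$ equals $\ph(q)^{-1}\sum_{\chi\notin\mathcal X_q}|\tilde u(\chi)|^2$. Write $q=tg$, where $t$ is the conductor of $\chi$. By the classical large sieve, these terms contribute
\[
\ll\frac MQ\sum_{g\ll Q}\frac1{\ph(g)}\sum_{R<t\ll Q}\frac1{\ph(t)}\sideset{}{^*}\sum_{\chi\bmod t}\Big|\sum_{(k,g)=1}u(k)\chi(k)\Big|^2
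\lesssim V_0\Big(\frac QK+\frac1R\Big).
\]
This is acceptable because $Q/K\pl x^{-\eta}$. For $h\ne0$ we expand $|A_q-B_q|^2$.

\medskip
\noindent\textbf{The terms containing $B_q$.}
The term $|B_q|^2$ produces Gauss sums $\sum_{m\bmod q}\chi(m)\e(hm/q)$, with $\chi$ of conductor at most $R^2$. These are bounded by $R(h,q)$, so the contribution is $\pl V_0H^2/Q$.

For the cross terms, $\sum_{m\bmod q}A_q(m)\ov{B_q(m)}\e(hm/q)$ equals
\[
\frac1{\ph(q)}\sum_{\substack{t\mid q\\t\le R}}\ \sideset{}{^*}\sum_{\chi\bmod t}\ \sum_{(kk',q)=1}u(k)\ov{u(k')}\chi(k)\ov\chi(k')\,\e\Big(\frac{ah\ov k}q\Big).
\]
Fix $\chi,k,k',h$ and sum over $q$. We use the reciprocity law
\begin{equation}\label{eq:rec}
\e\Big(\frac{ah\ov k}q\Big)=\e\Big(-\frac{ah\ov q}k\Big)\e\Big(\frac{ah}{kq}\Big).
\end{equation}
Remove the condition $(q,ak')=1$ by M\"obius inversion, and write $q/\ph(q)=\sum_{g\mid q}\mu^2(g)/\ph(g)$. At a cost $\lesssim1$, we are left with sums of $\e(-ah\ov q/k)$ over the multiples $q$ of a fixed integer. They carry a weight of total variation $\ll M/Q^2$.

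Since $k$ is rough and $|ah|<z$, we have $(ah,k)=1$. So \eqref{eq:weil1} bounds each sum by $\lesssim MK^{1/2}/Q^2$. The cross terms therefore contribute
\[
\pl V_0HK^{1/2}/Q\pl V_0X^{3\sigma/2-1/4},
\]
which is acceptable as $\sigma\le1/10$.

\medskip
\noindent\textbf{The term $|A_q|^2$.}
Here the sum over $m$ equals
\[
\sum_{\substack{k_1\equiv k_2\,(q)\\(k_1,q)=1}}u(k_1)\ov{u(k_2)}\,\e\Big(\frac{ah\ov{k_1}}q\Big).
\]
For $k_1=k_2$ we add and subtract the term $h=0$ and undo the Poisson summation. By the divisor bound, both resulting sums are $\lesssim MK=V_0Q/K$.

The terms $k_1<k_2$ give the complex conjugate of the terms $k_1>k_2$. So we may assume that $k_1-k_2=qr_0$ with $1\le r_0\ll K/Q$. Apply \eqref{eq:rec} and drop its last factor, at a cost $\pl V_0H^2/(KQ)$. Detect $(q,a)=1$ by $\sum_{t\mid(q,a)}\mu(t)$, and put
\[
r=r_0t,\qquad a'=a/t,\qquad v=(k_2-k_1)/r=-q/t.
\]
Then $r\pl X^\sigma$. In particular $r<z$, so $(k_1k_2,r)=1$. The phase is now $\e(a'h\ov v/k_1)$, and the arithmetic conditions say that $v$ is an integer coprime to $k_1$.

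It remains to separate the variables in the weight
\[
\psi\Big(\frac qQ\Big)\frac Mq\wh\psi\Big(\frac{hM}q\Big)=\frac MQ\int_{\xi\asymp1}g_\xi\Big(\frac qQ\Big)\e\Big(-\frac{h\xi M}Q\Big)d\xi,
\]
where $g_\xi(y)=\psi(y)\psi(\xi y)$. Put $T=K/(r_0Q)\gg1$, $k_2=Ke^{y_1}$ and $k_1=k_2e^{y_2/T}$. Then
\[
g_\xi(q/Q)=\psi(e^{y_1})\,g_\xi\big(Te^{y_1}(e^{y_2/T}-1)\big).
\]
As a function of $(y_1,y_2)$, this has bounded support and bounded derivatives, uniformly in $T$ and $\xi$. By Fourier inversion it is an integral of functions $k_1^{it_1}k_2^{it_2}$ against a measure of bounded total variation.

Now write $k_1=c$ and $k_2=dl$, absorb $l^{it_2}$ into the coefficient of $l$, and take absolute values in $c$ and $d$. By Lemma~\ref{lem:exp} the contribution is
\[
\pl\frac MQ\sum_{t\mid a}\sum_{r_0\ll K/Q}x^{-\eta/4}\frac{K^2}{r_0t}\pl x^{-\eta/4}V_0 .\qedhere
\]
\end{proof}

\section{A Bombieri--Vinogradov-type theorem with sparse large moduli}\label{sec:BV}

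We now turn to the primes. Put
\[
E_\delta(x;q)=\max_{\substack{0<|a|\le x^\delta\\(a,q)=1}}\Big|\pi(x;q,a)-\frac{\pi(x)}{\ph(q)}\Big|.
\]

\begin{theorem}[Equidistribution with a power-saving exceptional set]\label{th:main}
There are absolute constants $C,\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, let $x$ be large in terms of $\delta$, and let $1\le Q\le x^{1/2+\delta}$. Then
\[
E_\delta(x;q)\le C\delta\,\frac{\pi(x)}{\ph(q)}
\]
for all $q\le Q$, with at most $Qx^{-\delta}$ exceptions.
\end{theorem}

\begin{remark}\label{rem:zero}
For characters of conductor at most $R$ we use the theorem that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$ \cite{OA}. It is also contained in \cite{Al,Liu}. For nonprincipal $\chi$ of modulus at most $x$, it gives
\begin{equation}\label{eq:qrh}
\sum_{p\le y}\chi(p)\lesssim y^{7/8}\qquad(y\le x).
\end{equation}
If $q$ has no prime factor up to $x^{6\delta}$, then $\mathcal X_q$ contains only the principal character. For such moduli, and in particular for Corollary~\ref{cor:norm}, the proof does not depend on \cite{Al,Liu,OA}.
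\end{remark}

\begin{remark}
For fixed $a$, the theorem of \cite{BFI3} has the smaller relative error $O(\delta^2)$, but only on average over all $q\sim Q$. It gives no information on any prescribed set of $o(Q)$ moduli.
\end{remark}

We keep the parameters \eqref{eq:par}. From now on every sequence is restricted to $n\le x$ before $\Delta$ or $\Delta_R$ is applied. Call $f$ \emph{negligible} if
\[
\sq_q|\Delta(f;q)|\lesssim x^{1-3\delta}.
\]
By the divisor bound applied to $n-a$, a sequence $f\lesssim1$ with $\lesssim x/R$ nonzero terms is negligible. The term $n=a$ contributes only $\lesssim Q$.

\begin{lemma}\label{lem:small}
Let $f(n)=\sum_{n=mp,\ p\in I_m}g(m)$, where $g\lesssim1$ and each $I_m\subset[w,x/m]$ is an interval. If $f$ satisfies \eqref{eq:goal}, then $f$ is negligible.
\end{lemma}

\begin{proof}
For nonprincipal $\chi\in\mathcal X_q$, the bound \eqref{eq:qrh} gives
\[
\tilde f(\chi)\lesssim\sum_{m\le x/w}(x/m)^{7/8}\ll xw^{-1/8}.
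\]
Hence the sum over $q$ of $|\Delta(f;q)-\Delta_R(f;q)|$ is $\pl x^{1-\eta/8}$.
\end{proof}

The next two lemmas hold for every modulus. Let $\theta_y$ be the indicator function of the integers without prime factors below $y$. We recall the fundamental lemma of the sieve \cite[Lemma~6.3]{IK}. For $s\ge1$ there are weights $|\mu_e^\pm|\le1$, supported on $e\le y^s$, such that
\[
1*\mu^-\le\theta_y\le1*\mu^+,
\]
and, uniformly for $t\ge1$,
\begin{equation}\label{eq:FL}
\sum_e\frac{\mu_e^\pm}{e^t}=\big(1+O(\exp(-s))\big)\prod_{p<y}(1-p^{-t}).
\end{equation}

\begin{lemma}\label{lem:div}
For $j\in\{1,2,3\}$ and every $q\sim Q$ with $(q,a)=1$,
\[
\Delta(\tau_j\theta_w;q)\ll\frac{\eta x}{\ph(q)\log x}.
\]
\end{lemma}

\begin{proof}
There is an absolute $c_0\in(0,1/10)$ such that, for $j\le3$, $(b,q)=1$ and $q\le y^{1/2+c_0}$,
\begin{equation}\label{eq:d3}
\sum_{\substack{n\le y\\n\equiv b\,(q)}}\tau_j(n)-\frac1{\ph(q)}\sum_{\substack{n\le y\\(n,q)=1}}\tau_j(n)\ll\frac{y^{1-c_0}}q .
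\end{equation}
This is classical for $j\le2$. For $j=3$ it is due to Friedlander and Iwaniec \cite{FI}; see also \cite{HB}.

Take the sieve weights for $y=w$ and $s=c_0/(10\eta)$. Put $\vartheta=1*\mu^+$ and $\kappa=1*(\mu^+-\mu^-)$, which are nonnegative. Since $\tau_j\theta_w=\theta_w^{*j}$, we have
\[
0\le\vartheta^{*j}-\tau_j\theta_w\le D:=j\,\kappa*\vartheta^{*(j-1)}.
\]
It follows that
\[
|\Delta(\tau_j\theta_w;q)|\le|\Delta(\vartheta^{*j};q)|+|\Delta(D;q)|+\frac2{\ph(q)}\sum_{n\le x}D(n).
\]
Each of $\vartheta^{*j}$ and $D$ is the convolution of $\tau_j$ with a sequence $O(\tau_3)$ supported up to $x^{3c_0/10}$. By \eqref{eq:d3}, the first two terms on the right are $\ll x^{1-c_0/2}/q$.

For the last term, \eqref{eq:FL} with $t=1$ and with $t=1+1/\log x$ gives
\[
\sum_{n\le y}\vartheta(n)\ll\frac y{\eta\log x}\quad(y\ge x^{1/4}),\qquad\sum_{n\le x}\frac{\vartheta(n)}n\ll\frac1\eta .
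\]
The same bounds hold for $\kappa$ with an extra factor $\exp(-s)$. In the convolution $D$, the terms with all factors below $x^{1/4}$ contribute $\lesssim x^{3/4}$. In the other terms we sum first over a factor that is at least $x^{1/4}$. Thus
\[
\sum_{n\le x}D(n)\ll\frac{\exp(-s)}{\eta^3}\frac x{\log x}\ll\frac{\eta x}{\log x}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:upper}
Let $q\le x$, $(b,q)=1$ and $Y_1,Y_2\ge x^{1/7}$. The number of pairs of rough integers $n_1\le Y_1$, $n_2\le Y_2$ with $n_1n_2\equiv b\pmod q$ is
\[
\ll\frac{Y_1Y_2}{\ph(q)(\log x)^2}+x^{1/100}q^{1/2+o(1)}.
\]
\end{lemma}

\begin{proof}
Majorize both indicator functions by $\vartheta=1*\mu^+$, with $y=x^{1/400}$ and $s=2$. For each pair of sieve variables coprime to $q$, apply \eqref{eq:weil2}. There are at most $x^{1/100}$ such pairs. The main terms add up to $\ph(q)^{-1}\sum_{(n_1n_2,q)=1}\vartheta(n_1)\vartheta(n_2)$. Drop the coprimality condition by positivity, and use \eqref{eq:FL}.
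\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
We claim that for every $Q\le x^{1/2+\delta}$ and $0<|a|\le x^\delta$ there is a negligible sequence $f$ such that
\begin{equation}\label{eq:claim}
\pi(x;q,a)-\frac{\pi(x)}{\ph(q)}=\Delta(f;q)+O\Big(\frac{\eta x}{\ph(q)\log x}\Big)
\end{equation}
for all $q\sim Q$ coprime to $a$.

This implies the theorem. Indeed, $|\Delta(f;q)|>x^{1-\delta/2}/Q$ holds for only $\lesssim Qx^{-5\delta/2}$ of these moduli. Summing over $a$ and over dyadic ranges leaves $\lesssim Qx^{-3\delta/2}$ exceptions, and $\eta=C_0\delta$.

If $Q<x^{1/2-3\delta}$, the indicator function of the primes is itself negligible. To see this, use Vaughan's mean value theorem \cite[Ch.~28]{Da},
\[
\sum_{t\le T}\frac t{\ph(t)}\sideset{}{^*}\sum_{\chi\bmod t}\max_{y\le x}\Big|\sum_{n\le y}\Lambda(n)\chi(n)\Big|\lesssim x+x^{5/6}T+x^{1/2}T^2\qquad(T\le x).
\]
It bounds the contribution of the conductors above $R$ by $\lesssim x/R+x^{5/6}+x^{1/2}Q$. By \eqref{eq:qrh}, the other nonprincipal characters contribute $\lesssim Rx^{7/8}$. So we may assume \eqref{eq:par}.

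Let $\rho$ be the indicator function of the rough integers greater than $1$. We have $z^7>x$. By Linnik's identity, $\sum_{j\le6}(-1)^{j+1}\rho^{*j}(n)/j$ equals $\theta_z(n)\Lambda(n)/\log n$ for $1<n\le x$. Expanding the first three terms, we find that the indicator function of the primes agrees with
\begin{equation}\label{eq:linnik}
\Big(3-\frac32\tau_2+\frac13\tau_3\Big)\theta_z-\frac14\rho^{*4}+\frac15\rho^{*5}-\frac16\rho^{*6}
\end{equation}
at all but $O(x^{1/2})$ integers $n\le x$.

\medskip
\noindent\textbf{At most three factors.}
Let $P^-(m)$ be the least prime factor of $m$. Apart from the $O(x/w)$ integers divisible by the square of a prime $p\ge w$, we have
\[
\tau_j(n)\theta_z(n)=\tau_j(n)\theta_w(n)-j\sum_{\substack{n=mp\\w\le p<\min(z,P^-(m))}}\tau_j(m).
\]
Lemma~\ref{lem:div} handles the first term on the right. Split the second into dyadic boxes $m\sim M$, $p\sim L$ with $w\le L\le z$. The boxes with $ML<x/R$ are negligible.

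In the other boxes, Perron's formula removes the conditions $mp\le x$ and $p<P^-(m)$ at the cost of a factor $O((\log x)^2)$. Theorem~\ref{th:short} then gives \eqref{eq:goal} for the original box. By Lemma~\ref{lem:small}, the box is negligible.

\medskip
\noindent\textbf{Critical boxes.}
For $j=4,5,6$, split $\rho^{*j}$ into boxes $m_i\sim M_i$ with $M_i\ge z$, ordered so that $M_1\le\dots\le M_j$. We may assume that $X=M_1\cdots M_j$ lies in $[x/R,x]$. Write $M_i=X^{\nu_i}$, so that $\sum\nu_i=1$. Call the box \emph{critical} if one of the following holds:
\begin{enumerate}
\item $\nu_1\le1/6+\eta$;
\item $j=5$ and $\nu_1\ge1/5-\eta$;
\item $j=4$ and $|\nu_2+\nu_3-1/2|\le\eta$;
\item $j=4$ and $|\nu_2+\nu_3-\nu_4|\le\eta$.
\end{enumerate}
Every box with $j=6$ is critical.

In cases (1)--(3), each integer $n$ in the box is a product $n_1n_2$ of rough integers with $n_1=x^{\gamma+O(\eta)}$, where $\gamma\in\{1/6,1/5,1/2\}$. We put $n_0=1$ in these cases. In case (4) we have $\nu_1+2\nu_4=1+O(\eta)$ and $\nu_1\le1/5+\eta$. So $n=n_0n_1n_2$ with rough factors satisfying
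\[
n_0\le x^{1/5+O(\eta)},\qquad n_1=(x/n_0)^{1/2}x^{O(\eta)}.
\]

For each $n_0$, the variable $n_1$ lies in $O(\eta\log x)$ dyadic ranges. Moreover $\sum1/n_0\ll1$, since $n_0$ is rough. By Lemma~\ref{lem:upper}, the number of $n\le x$ with $n\equiv a\pmod q$ that occur in some critical box is
\[
\ll\frac{\eta x}{\ph(q)\log x}+x^{1/5+1/100+1/4+O(\eta)}\ll\frac{\eta x}{\ph(q)\log x}.
\]
The same argument with modulus $1$ bounds the total number of such $n\le x$ by $O(\eta x/\log x)$. Since $\rho^{*j}(n)\le6^6$ for $n\le x$, the critical boxes together fit into the error term of \eqref{eq:claim}.

\medskip
\noindent\textbf{The other boxes.}
Now $\nu_1>1/6+\eta$. We group the factors as $n=mdl$, where $m,d,l$ are the variables of $\alpha,\beta,\gamma$ in Theorem~\ref{th:triple}. There are four cases.

\smallskip
(i) \emph{$j=4$ and $\nu_2+\nu_3>1/2+\eta$.} Take $l=m_2$ and $d=m_3$. Then $\sigma>\eta$ and
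\[
1/6+\eta<\lambda\le1/4+\sigma/2\le\nu_4.
\]
From $\nu_1+\nu_4=1/2-\sigma$ we get $3\sigma<1/6-2\eta$. Hence
\[
\lambda-3\sigma>3\eta,\qquad\lambda+\sigma<1/3-\eta,\qquad\lambda+4\sigma<1/2-3\eta .
\]
Also $\sigma<1/18$ and $\lambda<5/18$. So $(\sigma,\lambda)$ is admissible by (a).

\smallskip
(ii) \emph{$j=4$ and $\nu_4+\eta<\nu_2+\nu_3<1/2-\eta$.} Take $l=m_1$ and $d=m_4$. Then
\[
\sigma=1/2-\nu_2-\nu_3>\eta,\qquad\lambda-2\sigma=\nu_2+\nu_3-\nu_4>\eta .
\]

(iii) \emph{$j=4$ and $\nu_4>\nu_2+\nu_3+\eta$.} Take $l=m_1$ and $d=m_2m_3$. Then
\[
\sigma=1/2-\nu_4>3\eta,\qquad\lambda-2\sigma=\nu_4-\nu_2-\nu_3>\eta .
\]

(iv) \emph{$j=5$ and $\nu_1<1/5-\eta$.} Take $l=m_3$ and $d=m_1m_2$. Then
\[
\sigma=1/2-\nu_4-\nu_5>3\eta,\qquad\lambda-2\sigma=(\nu_5-\nu_1)+(\nu_4-\nu_2)>\eta .
\]

In cases (ii)--(iv), the formula for $\sigma$ also shows that $\sigma\le1/2-2\lambda$. Hence $\lambda\le1/4$ and $\sigma\le1/10$. If $\lambda\le0.217$, then
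\[
103\lambda+39\sigma\le25\lambda+19.5\le24.925,
\]
so (b) holds. If $\lambda>0.217$, then
\[
\lambda-3\sigma\ge7\lambda-\tfrac32>0.019,\quad\lambda+\sigma<0.283,\quad\lambda+4\sigma\le2-7\lambda<0.481,
\]
so (a) holds.

In all four cases $l<2x^{3/10}<z^2$, so $l$ runs exactly over the primes of a dyadic interval. Remove the condition $mdl\le x$ by Perron's formula and apply Theorem~\ref{th:triple}. By Lemma~\ref{lem:small}, the box is negligible.

There are $O((\log x)^6)$ boxes in all. We have now treated every term of \eqref{eq:linnik}, which proves \eqref{eq:claim} and the theorem. \qed

\subsection{Limits of the method}
One expects an asymptotic formula for all reduced classes and all $q\le x^{1-\varepsilon}$, with no exceptions. Theorem~\ref{th:main} is restricted to small residues, and its relative error does not tend to zero for fixed $\delta$. As in \cite{BFI3}, one obstruction to removing this error is the set of products of four primes close to $x^{1/4}$. We have not computed $\delta_0$, and the proof gives only a small value. Accordingly, the applications below need more variables than those of \cite{HM}. We do not reach the full range $n\ge4k$ of incomplete norm forms.

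\subsection{Polynomial moduli and shifted primes}\label{sec:adm}
We may assume that $C\delta_0\le1/2$ and $\delta_0<1/20$. For $P\in\mathbb Z[X_1,\dots,X_\ell]$, let $r_P^*(Y)$ be the largest number of times that $P$ takes one value on the box $\uq\sim Y$, that is, on $[Y,2Y)^\ell$. In the normalization of \cite{HM} we obtain the following result. It needs no assumption on the factorization of $P$ or of its values.

\begin{cor}\label{cor:poly}
Let $0<\delta\le\delta_0/2$. Let $P$ have degree $k$ and $\ell\ge(1-\delta)k$ variables, and suppose that $r_P^*(Y)=Y^{o(1)}$. If $x$ is large in terms of $P$ and $\delta$, and $1\le Y^k\le x^{1/2+\delta}$, then
\[
\sum_{\substack{\uq\sim Y\\P(\uq)\ge1}}\ph(P(\uq))\,E_\delta(x;P(\uq))\le3C\delta\,\pi(x)\,\#\{\uq\sim Y\}.
\]
\end{cor}

\begin{proof}
The values of $P$ on the box are $O(Y^k)$. Apply Theorem~\ref{th:main} with $2\delta$ in place of $\delta$. The number of $\uq$ with an exceptional value is $\lesssim Y^kx^{-2\delta}\le Y^\ell x^{-\delta}$, and each of them contributes $O(x)$. Every other $\uq$ contributes at most $2C\delta\pi(x)$.
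\end{proof}

For the existence of primes, only the size of the set of moduli matters.

\begin{cor}\label{cor:set}
Let $\mathcal S\subset\mathbb N$ contain at least $y^{1-\delta_0}$ elements of $[y,2y)$ for arbitrarily large $y$. Then there are infinitely many primes $p$ such that $p-1$ has a divisor $d\in\mathcal S$ with $d\ge\frac12p^{1/2+\delta_0}$.
\end{cor}

\begin{proof}
For such a $y$, define $x$ by $x^{1/2+\delta_0}=2y$. Theorem~\ref{th:main} has at most $2yx^{-\delta_0}=o(y^{1-\delta_0})$ exceptions up to $2y$. So some $d\in\mathcal S$ with $d\sim y$ satisfies $\pi(x;d,1)\ge\pi(x)/(2\ph(d))>0$. Any prime $p$ counted here has $y<p\le x$, and $d\ge\frac12x^{1/2+\delta_0}$.
\end{proof}

For example, $\mathcal S$ may be the set of Piatetski-Shapiro primes $\lfloor m^c\rfloor$ with $1<c<1+\delta_0$ \cite{PS}, or the set of primes missing a given digit in a sufficiently large base \cite{MayD}. We conclude with the problem considered in \cite{HM}.

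\begin{cor}\label{cor:norm}
Let $\omega$ be an algebraic integer of degree $n$, and let $\mathbb K=\mathbb Q(\omega)$. For an integer $1\le k<\delta_0n$, put
\[
N_{\mathbb K}(\uq)=N_{\mathbb K/\mathbb Q}(q_1+q_2\omega+\dots+q_{n-k}\omega^{n-k-1}).
\]
Then there are infinitely many primes $p$ such that $p-1$ has a prime divisor
\[
d=|N_{\mathbb K}(\uq)|\ge\tfrac12p^{1/2+\delta_0},\qquad\uq\in\mathbb N^{n-k}.
\]
\end{cor}

\begin{proof}
We have $n\ge4k$, and the form has no fixed prime divisor because it represents $1$. By Maynard's theorem \cite[Thm.~1.1]{MayN}, the value $|N_{\mathbb K}(\uq)|$ is prime for $\gg Y^{n-k}/\log Y$ points $\uq\in[1,Y]^{n-k}$.

A prime is the norm of at most $n$ ideals. By Dirichlet's unit theorem, an ideal has $O((\log Y)^{n-1})$ generators whose conjugates are all $O(Y)$. So we obtain at least $Y^{n-k-o(1)}$ distinct primes of size $O(Y^n)$. Since $k<\delta_0n$, some dyadic interval $[y,2y)$ contains at least $y^{1-\delta_0}$ of them, with $y\to\infty$ as $Y\to\infty$. Corollary~\ref{cor:set} completes the proof.
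\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} L.~Alp\"oge (with Claude). Announcement of a proof of the Riemann hypothesis and Dirichlet GRH, with Lean formalization, 20 November 2026.

\bibitem{BZ} S.~Baier and L.~Zhao. Bombieri--Vinogradov type theorems for sparse sets of moduli. \emph{Acta Arith.}, 125:187--201, 2006.

\bibitem{Ba1} R.~C. Baker. Primes in arithmetic progressions to spaced moduli. \emph{Acta Arith.}, 153:133--159, 2012.

\bibitem{Ba3} R.~C. Baker. Primes in arithmetic progressions to spaced moduli. III. \emph{Acta Arith.}, 179:125--132, 2017.

\bibitem{BFI2} E.~Bombieri, J.~B. Friedlander and H.~Iwaniec. Primes in arithmetic progressions to large moduli. II. \emph{Math. Ann.}, 277:361--393, 1987.

\bibitem{BFI3} E.~Bombieri, J.~B. Friedlander and H.~Iwaniec. Primes in arithmetic progressions to large moduli. III. \emph{J. Amer. Math. Soc.}, 2:215--224, 1989.

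\bibitem{BFIc} E.~Bombieri, J.~B. Friedlander and H.~Iwaniec. Some corrections to an old paper. arXiv:1903.01371.

\bibitem{Da} H.~Davenport. \emph{Multiplicative number theory}. Third edition, Springer, 2000.

\bibitem{DI} J.-M. Deshouillers and H.~Iwaniec. Kloosterman sums and Fourier coefficients of cusp forms. \emph{Invent. Math.}, 70:219--288, 1982.

\bibitem{Dr1} S.~Drappeau. Th\'eor\`emes de type Fouvry--Iwaniec pour les entiers friables. \emph{Compos. Math.}, 151:828--862, 2015.

\bibitem{Dr2} S.~Drappeau. Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method. \emph{Proc. Lond. Math. Soc.}, 114:684--732, 2017.

\bibitem{Fo} \'E.~Fouvry. Autour du th\'eor\`eme de Bombieri--Vinogradov. II. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 20:617--640, 1987.

\bibitem{FI} J.~B. Friedlander and H.~Iwaniec. Incomplete Kloosterman sums and a divisor problem. \emph{Ann. of Math.}, 121:319--350, 1985.

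\bibitem{HM} K.~Halupczok and M.~Munsch. Large sieve estimate for multivariate polynomial moduli and applications. arXiv preprint, October 2021.

\bibitem{HB} D.~R. Heath-Brown. The divisor function $d_3(n)$ in arithmetic progressions. \emph{Acta Arith.}, 47:29--56, 1986.

\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic number theory}. Amer. Math. Soc., 2004.

\bibitem{KS} H.~H. Kim. Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$. With Appendix 2 by H.~H. Kim and P.~Sarnak. \emph{J. Amer. Math. Soc.}, 16:139--183, 2003.

\bibitem{Liu} B.~Liu. On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions. arXiv:2611.38136.

\bibitem{MayD} J.~Maynard. Primes with restricted digits. \emph{Invent. Math.}, 217:127--218, 2019.

\bibitem{MayN} J.~Maynard. Primes represented by incomplete norm forms. \emph{Forum Math. Pi}, 8:e3, 2020.

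\bibitem{MayI} J.~Maynard. Primes in arithmetic progressions to large moduli I: Fixed residue classes. arXiv:2006.06572.

\bibitem{Mer} J.~Merikoski. On the largest square divisor of shifted primes. \emph{Acta Arith.}, 196:349--386, 2020.

\bibitem{Mik} H.~Mikawa. On primes in arithmetic progressions. \emph{Tsukuba J. Math.}, 25:121--153, 2001.

\bibitem{OA} OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$. Preprint, 30 September 2026, \url{github.com/openai/math}.

\bibitem{PS} I.~I. Piatetski-Shapiro. On the distribution of prime numbers in sequences of the form $[f(n)]$. \emph{Mat. Sbornik}, 33:559--566, 1953.

\bibitem{TP} Two-point Chowla and multiplicative functions at shifted primes. Preprint, arXiv:2612.15815.

\end{thebibliography}
\end{document}
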